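\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\priced}{\textsc{PricedGreedy}}
\newcommand{\netgreedy}{\textsc{NetGreedy}}

\title{What Price Non-Monotonicity? Greedy with Prices for $k$-Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present \priced, a deterministic algorithm that maximizes a non-negative submodular function over a $k$-system with approximation ratio $(k+1)^2/k=k+2+1/k$. The best previous ratio, even with randomization, was $(1+\sqrt{k})^2$. Feldman, Harshaw and Karbasi asked whether an additive term of order $\sqrt{k}$ is necessary, and our result shows that it is not. The algorithm runs a greedy procedure many times and charges for every element a price that rises whenever the element is used. At an arbitrarily small loss in the ratio, it needs only a nearly linear number of oracle queries.

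We also prove two hardness results, valid for all algorithms that make subexponentially many queries. First, for every integer $k\ge2$, the ratio $k+1$ of the greedy algorithm is optimal for monotone objectives. The previous lower bound was about $k+1/2$. It follows that our ratio is within an additive $1+1/k$ of optimal. Second, non-monotone objectives are strictly harder when $k$ is large: the ratio $k+7/6-O(1/k)$ cannot be achieved for them.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many selection problems ask for a set that maximizes a function with diminishing returns while satisfying several combinatorial restrictions. The class of $k$-systems covers a wide range of such restrictions, including intersections of $k$ matroids, $k$-set packing and the $k$-extendible systems. For a monotone submodular objective, the greedy algorithm has ratio $k+1$ on every $k$-system \cite{FNW78,CCPV11}.

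For non-monotone objectives, the known guarantees depend on the class of the constraint. Feldman, Harshaw and Karbasi \cite{FHK20} obtained the ratio $(k+1)^2/k$ for $k$-extendible systems, but only $(1+\sqrt{k+2})^2$ for general $k$-systems. Cui et al.\ \cite{CHZ21} lowered the second ratio to $(1+\sqrt k)^2$ using randomization, and to our knowledge this is still the best bound. The strongest known hardness is about $k+1/2$ \cite{FHK17,FHK20}, and \cite{FHK20} left open whether the term of order $\sqrt k$ can be removed.

That term comes from a trade-off. A greedy solution $S$ is naturally compared with $f(\OPT\cup S)$, which may be far below $f(\OPT)$. The usual remedy is to build $\ell$ disjoint solutions, so that the average of $f(\OPT\cup S)$ is at least $(1-1/\ell)f(\OPT)$. However, each solution then loses access to the optimal elements held by the others. In \cite{FHK20} the resulting ratio is $(k+\ell)/(1-1/\ell)$, which is smallest when $\ell$ is about $\sqrt k$.

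Our main contribution is \priced, which replaces disjointness by prices. Every solution may use every element, but the greedy rule subtracts the price of an element from its marginal gain. If an optimal element is missing from a solution, the analysis loses its price. If the element is present, the analysis gains $k$ times its price, because the greedy guarantee multiplies the net value of the solution by $k$. Thus one solution that contains an element compensates for $k$ solutions that do not. A multiplicative update balances these two effects, and at the same time keeps every element out of all but roughly a $1/(k+1)$ fraction of the solutions. This gives the ratio $(k+1)^2/k$ for all $k$-systems, which is smaller than $(1+\sqrt k)^2$ for every $k>1$.

We then ask for the optimal ratio. For monotone objectives we determine it: it is $k+1$ for every integer $k\ge2$. One might expect $k+1+o(1)$ to be the answer for non-monotone objectives too, and we show that this is false. For large $k$, the optimal non-monotone ratio lies between $k+7/6-o(1)$ and $k+2+o(1)$; we do not determine the exact additive constant. Table~\ref{tab:summary} summarizes the results.

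\begin{table}[t]
\centering
\begin{tabular}{l|c|c|c}
\textbf{Algorithm} & \textbf{Ratio} & \textbf{Queries} & \textbf{Deterministic}\\\hline
Feldman et al.\ \cite{FHK20} & $(1+\sqrt{k+2})^2$ & $O(kn^2)$ & yes\\
Cui et al.\ \cite{CHZ21} & $k+\sqrt k+\lceil\sqrt k\rceil+1$ & $O(\sqrt k\,n^2)$ & yes\\
Cui et al.\ \cite{CHZ21} & $(1+\sqrt k)^2$ & $O(n^2)$ & no\\
Theorem~\ref{thm:exact} & $k+2+1/k$ & $\tilde O(kn^5)$ & yes\\
Theorem~\ref{thm:fast} & $(1-\eps)^{-1}(k+2+1/k)$ & $\tilde O(kn/\eps^3)$ & yes\\\hline\hline
\textbf{Hardness} & \textbf{Ratio} & \textbf{Objective} & \textbf{Range}\\\hline
Feldman et al.\ \cite{FHK17,FHK20} & $(1-e^{-1/k})^{-1}-\eps$ & monotone & $k\ge1$\\
Theorem~\ref{thm:mono} & $k+1-\eps$ & monotone & $k\ge2$\\
Theorem~\ref{thm:nonmono} & $k+7/6-7/k$ & non-monotone & $k\ge43$
\end{tabular}
\caption{Results for $k$-systems on $n$ elements. The algorithms allow non-monotone objectives. The notation $\tilde O$ hides logarithmic factors, and $(1-e^{-1/k})^{-1}=k+1/2+O(1/k)$.}
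\label{tab:summary}
\end{table}

\paragraph{Organization}
Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} describes and analyzes \priced. Section~\ref{sec:hard} proves the hardness results, and Section~\ref{sec:conclusion} lists what remains open.

\subsection{Related Work}\label{sec:related}

Gupta et al.\ \cite{GRST10} obtained a ratio of about $3k$ for non-monotone objectives over $k$-systems by running the greedy algorithm repeatedly on a shrinking ground set. Sharper analyses reduced this to about $2k$ \cite{MBK16} and then to $k+O(\sqrt k)$ \cite{FHK17}. The algorithms of \cite{FHK20} and \cite{CHZ21}, which are the closest earlier work, grow disjoint solutions simultaneously. Random-order streaming versions of such problems are studied in \cite{BFLS26,Pass26}.

Better ratios are known for subclasses. For $k$-extendible systems, the ratio $(k+1)^2/k$ was first achieved by subsampling \cite{FHK17} and later deterministically \cite{FHK20}. We extend this ratio to all $k$-systems, but we do not improve it on that subclass. Local search does better for intersections of $k\geq 2$ matroids \cite{LSV10}, and Feldman and Ward \cite{FW26} recently obtained $0.819k+o(k)$ for matroid $k$-parity constraints. For a single matroid, a ratio of about $1/0.401$ can be achieved deterministically \cite{CLSZ26}.

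Our algorithm combines known tools. The inner procedure is the threshold greedy algorithm of Badanidiyuru and Vondr\'ak \cite{BV14}, and its analysis adapts the standard charging argument for $k$-systems \cite{CCPV11,GRST10}. The price update is an instance of the multiplicative weights method \cite{AHK12}, which Azar and Gamzu \cite{AG12} applied to submodular maximization with packing constraints. Using dual prices to turn an approximation algorithm into a distribution with bounded marginals goes back at least to Carr and Vempala \cite{CV02}. Buchbinder and Feldman \cite{BF16} used explicit distributions with bounded marginals to derandomize algorithms for non-monotone objectives. What we add is the observation that, on a $k$-system, the prices cancel in the greedy guarantee at frequency $1/(k+1)$.

Like the lower bounds of \cite{BV14,FHK17,FHK20}, ours hide a large independent set from the independence oracle. The objective in Section~\ref{sec:nonmono}, where one element cancels the value of a group of others, resembles a gadget of Oveis Gharan and Vondr\'ak \cite{OV11}.

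\section{Preliminaries}\label{sec:prelim}

Let $\cN$ be a ground set of size $n$. We write $S+u$ for $S\cup\{u\}$ and $f(u\mid S)$ for $f(S+u)-f(S)$. A function $f\colon2^\cN\to\mathbb R$ is \emph{submodular} if $f(u\mid A)\ge f(u\mid B)$ whenever $A\subseteq B$ and $u\notin B$. It is \emph{monotone} if all these marginal gains are non-negative. For $\lambda\colon\cN\to\mathbb R$, we let $\lambda(S)=\sum_{u\in S}\lambda(u)$.

An \emph{independence system} is a non-empty family $\cI\subseteq2^\cN$ that is closed under taking subsets. Its members are called \emph{independent}. An element $u\notin S$ is \emph{blocked} by $S\in\cI$ if $S+u\notin\cI$. A \emph{base} of $B\subseteq\cN$ is a maximal independent subset of $B$. For $k\ge1$, the system is a \emph{$k$-system} if $|X|\le k|S|$ for all bases $X,S$ of the same set.

\begin{observation}\label{obs:system}
Let $S$ and $X$ be independent in a $k$-system. If every element of $X\setminus S$ is blocked by $S$, then $|X|\le k|S|$.
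\end{observation}
\begin{proof}
The set $S$ is a base of $S\cup X$, and $X$ extends to another base of this set.
\end{proof}

Our problem is to maximize a non-negative submodular function $f$ over a $k$-system $\cI$, given a value oracle for $f$ and an independence oracle for $\cI$. We denote an optimal solution by $\OPT$. An algorithm has ratio $\rho$ if it always returns an independent set, and the expected value of this set is at least $f(\OPT)/\rho$. We use two known results.

\begin{lemma}[Lemma~2.2 of \cite{BFNS14}]\label{lem:bfns}
Let $g$ be non-negative and submodular, and let $R$ be a random set that contains each element with probability at most $p$. Then $\bE[g(R)]\ge(1-p)g(\varnothing)$.
\end{lemma}

\begin{lemma}[Hoeffding \cite{Hoe63}]\label{lem:hoeffding}
If $Y$ is a sum of $r$ independent random variables, each confined to an interval of length $L$, then $\Pr[Y\le\bE[Y]-x]\le\exp(-2x^2/(rL^2))$ for all $x\ge0$.
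\end{lemma}

\section{Priced Greedy}\label{sec:alg}

In this section we assume that every element $u$ satisfies $\{u\}\in\cI$ and $f(u\mid\varnothing)>0$. Other elements can be deleted without changing the optimal value, and if no element remains then $\varnothing$ is optimal. Let $\Delta=\max_{u\in\cN}f(u\mid\varnothing)$, and note that $0<\Delta\le f(\OPT)$. The algorithms have an accuracy parameter $\delta\in(0,1/10]$.

The subroutine \netgreedy\ (Algorithm~\ref{alg:net}) receives non-negative prices $\lambda$. It selects elements according to their \emph{net gain} $f(u\mid S)-\lambda(u)$, using a decreasing sequence of thresholds.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\netgreedy$(\lambda,\delta)$}\label{alg:net}
Let $\tau_i=(1-\delta)^i\Delta$ for $0\le i\le q$, where $q$ is the least integer with $(1-\delta)^q\le\delta/n$.\;
$S\gets\varnothing$.\;
\For{$i=0$ \KwTo $q$}{
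 \For{every $u\in\cN\setminus S$}{
  \lIf{$S+u\in\cI$ and $f(u\mid S)-\lambda(u)\ge\tau_i$}{add $u$ to $S$.}
 }
}
\Return{$S$}.
\end{algorithm}

\priced\ (Algorithm~\ref{alg:priced}) calls this subroutine for $\ell$ rounds. After each round it raises the prices of the selected elements and lowers all other prices at a rate that is $k$ times slower. It may optionally be given a \emph{seed}, an element whose price is always zero. Seeds serve only to remove the error term from the ratio.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\priced$(\cN,f,\cI,k,\delta)$, with an optional seed $z$}\label{alg:priced}
Let $\ell=\lceil k\delta^{-2}\ln(2n/\delta)\rceil$.\;
Set $\lambda_1(u)\gets\delta\Delta/n$ for every $u\in\cN$. If there is a seed $z$, set $\lambda_1(z)\gets0$.\;
\For{$t=1$ \KwTo $\ell$}{
 $S_t\gets\netgreedy(\lambda_t,\delta)$.\;
 Set $\lambda_{t+1}(u)\gets(1+\delta)\lambda_t(u)$ for $u\in S_t$, and $\lambda_{t+1}(u)\gets(1-\delta/k)\lambda_t(u)$ for $u\notin S_t$.\;
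}
\Return{the most valuable set among $S_1,\dots,S_\ell$}.
\end{algorithm}

\begin{observation}\label{obs:queries}
\priced\ returns an independent set and makes $O(kn\delta^{-3}\log^2(n/\delta))$ oracle queries.
\end{observation}
\begin{proof}
\netgreedy\ maintains independence. Each of its $\ell$ executions makes $q+1=O(\delta^{-1}\log(n/\delta))$ passes, with $O(n)$ queries per pass.
\end{proof}

The following two theorems are our algorithmic results.

\begin{theorem}\label{thm:exact}
For every $k\ge1$, there is a deterministic algorithm that maximizes a non-negative submodular function over a $k$-system with ratio $(k+1)^2/k$, using $\tilde O(kn^5)$ oracle queries.
\end{theorem}

\begin{theorem}\label{thm:fast}
For every $k\ge1$ and $\eps\in(0,1)$, \priced\ with $\delta=\eps/10$ and no seed has ratio $(1-\eps)^{-1}(k+1)^2/k$ on $k$-systems, and makes $\tilde O(kn/\eps^3)$ oracle queries.
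\end{theorem}

\subsection{A common analysis}

Both theorems follow from one proposition.

\begin{proposition}\label{prop:main}
Suppose that \priced\ runs either without a seed, or with a seed $z\in\OPT$ such that $f(z\mid\varnothing)=\Delta$. Let $\sigma=0$ in the first case and $\sigma=\Delta$ in the second. Then its output $S$ satisfies
\[
\frac{k+1}{1-\delta}\,f(S)\ \ge\ \Bigl(\frac{k}{k+1}-4\delta\Bigr)f(\OPT)+f(\varnothing)+\sigma .
\]
\end{proposition}

The first lemma analyzes a single round. Its essential feature is the factor $k$ in front of the price paid.

\begin{lemma}\label{lem:round}
Let $S$ be the output of $\netgreedy(\lambda,\delta)$, and let $A_0$ be the set selected in its first pass. For every $O\in\cI$,
\[
f(O\cup S)\ \le\ \frac{k+1}{1-\delta}f(S)+\lambda(O\setminus S)-k\lambda(S)+\delta\Delta-f(\varnothing)-\Delta\,|O\cap A_0| .
\]
\end{lemma}
\begin{proof}
Let $A_i$ be the solution after the pass with threshold $\tau_i$, and set $\tau_{q+1}=0$. For $o\in O\setminus S$ let $w(o)=f(o\mid S)-\lambda(o)$, so that $w(o)\le\Delta$. Define
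\[
X_i=\{o\in O\setminus S: w(o)\ge\tau_i\}\cup(O\cap A_0).
\]
Consider $o\in X_i\setminus A_0$. By submodularity, its net gain was at least $\tau_i$ when pass $i$ examined it. Since it was not selected, it was blocked at that time, and hence it is blocked by $A_i$. Observation~\ref{obs:system} therefore gives $|X_i|\le k|A_i|$, and so
\begin{equation}\label{eq:charge}
\sum_{i=0}^q(\tau_i-\tau_{i+1})|X_i|\ \le\ k\sum_{i=0}^q(\tau_i-\tau_{i+1})|A_i|\ \le\ k\bigl(f(S)-f(\varnothing)-\lambda(S)\bigr).
\end{equation}
The last step holds because an element selected in pass $i$ contributes $\tau_i$ to the middle sum and had net gain at least $\tau_i$.

On the left side of \eqref{eq:charge}, each element of $O\cap A_0$ contributes $\Delta$. Each $o\in O\setminus S$ with $w(o)\ge\tau_q$ contributes the largest threshold not exceeding $w(o)$, which is at least $(1-\delta)w(o)$. The remaining elements of $O\setminus S$ have total $w$-value at most $n\tau_q\le\delta\Delta$. Hence
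\[
\sum_{o\in O\setminus S}w(o)\ \le\ \frac{k}{1-\delta}\bigl(f(S)-f(\varnothing)-\lambda(S)\bigr)-\Delta\,|O\cap A_0|+\delta\Delta .
\]
By submodularity, $f(O\cup S)\le f(S)+\lambda(O\setminus S)+\sum_{o\in O\setminus S}w(o)$. The lemma follows, since $f(S)$, $f(\varnothing)$ and $\lambda(S)$ are non-negative and $k/(1-\delta)\ge k\ge1$.
\end{proof}

The next two lemmata describe the price process. One shows that the price terms of Lemma~\ref{lem:round} nearly cancel over time, and the other that no element is used often.

\begin{lemma}\label{lem:balance}
For every $u\in\cN$,
\[
\sum_{t\le\ell\,:\,u\notin S_t}\lambda_t(u)-k\sum_{t\le\ell\,:\,u\in S_t}\lambda_t(u)\ \le\ \frac{k\Delta}{n}.
\]
\end{lemma}
\begin{proof}
By the update rule, the left side telescopes to $(k/\delta)(\lambda_1(u)-\lambda_{\ell+1}(u))$. This is at most $(k/\delta)\lambda_1(u)\le k\Delta/n$.
\end{proof}

\begin{lemma}\label{lem:frequency}
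Every element other than the seed belongs to at most $\frac{1+4\delta}{k+1}\,\ell$ of the sets $S_1,\dots,S_\ell$.
\end{lemma}
\begin{proof}
Suppose that $u$ is selected in $c$ rounds. An element is selected only when its price is below $\Delta$, so no price ever exceeds $2\Delta$. Comparing the first and last prices of $u$ gives
\[
(1+\delta)^c(1-\delta/k)^{\ell-c}\le 2n/\delta .
\]
We have $\ln(1+\delta)\ge\delta(1-\delta)$, $\ln(1-\delta/k)\ge-\frac{\delta}{k(1-\delta)}$ and $\ln(2n/\delta)\le\delta^2\ell/k$. Taking logarithms and multiplying by $k(1-\delta)/\delta$ therefore yields
\[
ck(1-\delta)^2-(\ell-c)\le\delta\ell .
\]
Thus $c(k+1)(1-\delta)^2\le(1+\delta)\ell$. Finally, $(1+\delta)/(1-\delta)^2\le1+4\delta$ for $\delta\le1/10$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
In a seeded run, $z$ has price zero in every round and all other prices are positive. Hence the first pass of every round selects exactly $z$. So in both cases the term $\Delta\,|\OPT\cap A_0|$ of Lemma~\ref{lem:round} is at least $\sigma$ in every round.

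Prices are non-negative, so $\lambda_t(S_t)\ge\lambda_t(\OPT\cap S_t)$. Summing Lemma~\ref{lem:balance} over the elements of $\OPT$ then gives
\[
\sum_{t=1}^{\ell}\bigl(\lambda_t(\OPT\setminus S_t)-k\lambda_t(S_t)\bigr)\ \le\ k\Delta\ \le\ \delta\ell\Delta .
\]
We average Lemma~\ref{lem:round} over the rounds, with $O=\OPT$, and use $f(S_t)\le f(S)$ and $\Delta\le f(\OPT)$. The result is
\begin{equation}\label{eq:upper}
\frac1\ell\sum_{t=1}^\ell f(\OPT\cup S_t)\ \le\ \frac{k+1}{1-\delta}f(S)+2\delta f(\OPT)-f(\varnothing)-\sigma .
\end{equation}
Now let $R=S_t\setminus\OPT$ for a uniformly random round $t$. The seed, if there is one, never belongs to $R$. By Lemma~\ref{lem:frequency}, each element belongs to $R$ with probability at most $(1+4\delta)/(k+1)$. Lemma~\ref{lem:bfns}, applied to $g(X)=f(\OPT\cup X)$, shows that the left side of \eqref{eq:upper} is at least
\[
\frac{k-4\delta}{k+1}f(\OPT)\ \ge\ \Bigl(\frac k{k+1}-2\delta\Bigr)f(\OPT). \qedhere
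\]
\end{proof}

\subsection{Proofs of the approximation guarantees}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Since $k/(k+1)\ge1/2$, Proposition~\ref{prop:main} gives
\[
f(S)\ \ge\ (1-\delta)(1-8\delta)\frac{k}{(k+1)^2}f(\OPT)\ \ge\ (1-\eps)\frac{k}{(k+1)^2}f(\OPT).
\]
The query bound is Observation~\ref{obs:queries}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $\delta=1/(10n)$. For every $z\in\cN$, run \priced\ with seed $z$ on the restriction of the instance to
\[
\cN_z=\{u\in\cN:f(u\mid\varnothing)\le f(z\mid\varnothing)\},
\]
and return the best of the $n$ outputs. By Observation~\ref{obs:queries}, this takes $\tilde O(kn^5)$ queries.

The set $\OPT$ is non-empty by our assumption on the elements. Consider the run in which $z$ maximizes $f(z\mid\varnothing)$ over $\OPT$. The restricted system is a $k$-system that contains $\OPT$, and in it $\Delta=f(z\mid\varnothing)$. By submodularity $f(\OPT)\le f(\varnothing)+n\Delta$, so $f(\varnothing)+\Delta\ge10\delta f(\OPT)$. Proposition~\ref{prop:main} now shows that the output $S$ of this run satisfies
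\[
(k+1)f(S)\ \ge\ (1-\delta)\Bigl(\frac k{k+1}+6\delta\Bigr)f(\OPT)\ \ge\ \frac k{k+1}f(\OPT). \qedhere
\]
\end{proof}

\section{Hardness Results}\label{sec:hard}

The two results of this section are unconditional and apply to randomized algorithms. They hold even if the algorithm knows the objective completely, so only independence queries are counted. The parameters $k$ and $\eps$ are constants, and $n$ tends to infinity.

\begin{theorem}\label{thm:mono}
For every integer $k\ge2$ and every $\eps\in(0,1)$, no algorithm making $2^{o(n)}$ queries has ratio $k+1-\eps$ for maximizing a non-negative monotone submodular function over a $k$-system. This holds even when the objective is the rank function of a partition matroid.
\end{theorem}

\begin{theorem}\label{thm:nonmono}
For every integer $k\ge43$, no algorithm making $2^{o(n)}$ queries has ratio $k+7/6-7/k$ for maximizing a non-negative submodular function over a $k$-system.
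\end{theorem}

Theorem~\ref{thm:mono} matches the guarantee of the greedy algorithm. The condition $k\ge2$ is needed, because the ratio $e/(e-1)$ is achievable for matroids \cite{CCPV11}. The bound in Theorem~\ref{thm:nonmono} exceeds $k+1$ throughout its range, so it separates the two kinds of objectives.

\subsection{Planting a solution}

Both proofs hide a valuable independent set $O$. The first lemma reduces the $k$-system property to a condition that involves only the elements of $O$.

\begin{lemma}\label{lem:plant}
Let $k$ and $M$ be positive integers, let $O\subseteq\cN$, and let $\cJ$ be an independence system such that
\begin{enumerate}
\item $\cJ$ contains every set of size at most $M$, and $|O|\le k^2M$;
\item for every $S\in\cJ$, at most $k|S|$ elements of $O$ belong to $S$ or are blocked by $S$ in $\cJ$.
\end{enumerate}
Then $\cI=2^O\cup\{S\in\cJ:|S|\le kM\}$ is a $k$-system.
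\end{lemma}
\begin{proof}
The family $\cI$ is closed under subsets. Let $S$ and $X$ be bases in $\cI$ of the same set. We may assume that $X\not\subseteq S$. Then $S$ blocks some element in $\cI$, so $|S|\ge M$. If $X\not\subseteq O$, we get $|X|\le kM\le k|S|$. If $X\subseteq O$ and $|S|\ge kM$, we get $|X|\le k^2M\le k|S|$.

It remains to consider $X\subseteq O$ and $|S|<kM$. Here $S\not\subseteq O$, since otherwise $S\cup X$ would be independent. Therefore $S\in\cJ$. For $o\in X\setminus S$ we have $S+o\notin\cI$ and $|S+o|\le kM$, so $S+o\notin\cJ$. The second condition gives $|X|\le k|S|$.
\end{proof}

The second lemma is the standard indistinguishability argument.

\begin{lemma}\label{lem:hide}
Fix a non-negative function $f$ and a non-empty family $\cV\subseteq2^\cN$. Let $\cI$ be a random $k$-system that always contains $\cV$ and a random set $O$. Suppose that $\Pr[S\in\cI]\le\eta$ for every fixed $S\notin\cV$. Then every algorithm that makes at most $Q$ independence queries has ratio at least
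\[
\frac{\bE[f(O)]}{\max_{S\in\cV}f(S)+(Q+1)\,\eta\max_{S\subseteq\cN}f(S)} .
\]
\end{lemma}
\begin{proof}
Fix the random bits of the algorithm, and simulate it for at most $Q$ queries, answering according to $\cV$. The queried sets and the output, if there is one, are at most $Q+1$ sets that do not depend on $\cI$. With probability at least $1-(Q+1)\eta$, the families $\cI$ and $\cV$ agree on all of them. In that event the real execution equals the simulated one, and its output lies in $\cV$. Hence the denominator bounds the expected value of the output. An algorithm with ratio $\rho$ has expected value at least $\bE[f(O)]/\rho$.
\end{proof}

\subsection{Hardness for monotone objectives}

Let $m$ be a large integer, and set
\[
d=\lceil\eps m/2\rceil,\qquad r=(k+1)m-d,\qquad h=\lceil12k/\eps\rceil .
\]
The ground set consists of $r$ disjoint classes of size $h$, so $n=\Theta(m)$. Let $f(S)$ be the number of classes that $S$ meets. The planted set $O$ contains one uniformly random element of each class, chosen independently, so $f(O)=r$. Define
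\[
\cJ=\{S: f(S)\le m\ \text{ or }\ f(S\setminus O)\le m-d\}.
\]
A set that meets $m$ classes can block the planted elements of about $km$ other classes. It does not have to block the planted elements of its own $m$ classes, because they add no value. This is the source of the ratio $k+1$.

\begin{lemma}\label{lem:mono-system}
The system $\cJ$ satisfies the conditions of Lemma~\ref{lem:plant} with $M=m$.
\end{lemma}
\begin{proof}
Since $f$ is monotone, $\cJ$ is closed under subsets. It contains all sets of size at most $m$, and $|O|\le(k+1)m\le k^2m$ because $k\ge2$.

Let $S\in\cJ$. If $S$ blocks no element of $O$, the second condition is trivial. Otherwise $f(S\setminus O)>m-d$, since adding a planted element does not change $S\setminus O$. It follows that $f(S)=m$, and that every blocked element of $O$ lies in one of the $r-m$ classes missed by $S$. Also,
\[
|S\cap O|\le|S|-f(S\setminus O)<|S|-m+d .
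\]
So the number of elements of $O$ that are in $S$ or blocked is at most
\[
r-2m+d+|S|=(k-1)m+|S|\le k|S|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Let $\cI$ be the $k$-system given by Lemmata~\ref{lem:plant} and~\ref{lem:mono-system}. It always contains
\[
\cV=\{S:|S|\le km,\ f(S)\le m\}.
\]
Fix $S\notin\cV$, and note that $|S|>m\ge d$. Any $d$ given elements all lie in $O$ with probability at most $h^{-d}$. If $|S|>km$, then $S\in\cI$ requires $S\subseteq O$, which has probability at most $h^{-d}\le2^{-d}$. If $|S|\le km$, then $f(S)>m$, and $S\in\cI$ requires $S\subseteq O$ or $f(S\setminus O)\le m-d$. Either event implies $|S\cap O|\ge d$, which has probability at most
\[
\binom{km}{d}h^{-d}\le\Bigl(\frac{ekm}{dh}\Bigr)^d\le(e/6)^d\le2^{-d}.
\]
Thus Lemma~\ref{lem:hide} applies with $\eta=2^{-\Omega(n)}$. An algorithm with $2^{o(n)}$ queries has ratio at least $r/(m+o(1))$, which tends to $k+1-\eps/2$.
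\end{proof}

\subsection{Hardness for non-monotone objectives}\label{sec:nonmono}

Let $k\ge43$, and let $r$ be a large multiple of $k$. The ground set consists of $r$ groups. Each group has one \emph{center} and $2k$ classes of $k$ \emph{leaves} each, so $n=\Theta(r)$. For a set $S$ and a group $g$, let $S_g$ be the part of $S$ in $g$. Let $a_g\in\{0,1\}$ indicate whether $S$ contains the center of $g$, and let $j_g$ be the number of classes of $g$ that $S$ meets. The objective is
\[
f(S)=\sum_g\bigl(2a_g+(1-a_g)j_g\bigr).
\]
The marginal gain of a center is $2-j_g$. The marginal gain of a leaf is $1-a_g$ if its class has not been met, and $0$ otherwise. Both are non-increasing in $S$, so $f$ is submodular. It is clearly non-negative.

Let $\gamma=1/2+1/k$. Independently, each group is a \emph{leaf group} with probability $\gamma$ and a \emph{center group} otherwise. In a leaf group, $O_g$ contains one uniformly random leaf from each class. In a center group, $O_g$ contains only the center. The planted set $O=\bigcup_gO_g$ satisfies
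\begin{equation}\label{eq:planted}
\bE[|O|]=\Bigl(k+\frac52-\frac1k\Bigr)r,\qquad \bE[f(O)]=\Bigl(k+3-\frac2k\Bigr)r .
\end{equation}

The idea is that a planted center is worth two leaves but counts as only one blocked element. Moreover, a center need not be blocked at all once two classes of its group are met. The constraint will force a good solution to have many groups of value two.

We define the constraint through five \emph{loads}. Let $\phi_g=\max\{j_g,2a_g\}$. Three loads do not depend on $O$:
\[
D(S)=\sum_g\max\{j_g-2,0\},\qquad A(S)=\sum_g\one[\phi_g\ge1],\qquad F(S)=\sum_g\phi_g .
\]
They satisfy $f(S)\le F(S)$ and
\begin{equation}\label{eq:doubles}
\sum_g\one[\phi_g\ge2]=F(S)-A(S)-D(S).
\end{equation}
The other two loads are $A^*(S)=\sum_g\alpha_g$ and $F^*(S)=\sum_g\psi_g$. If $b_g$ denotes the number of classes of $g$ that $S\setminus O$ meets, their terms are as follows.
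\[
\begin{array}{l|c|c}
 & \alpha_g & \psi_g\\\hline
\text{leaf group} & 2k\cdot\one[\phi_g\ge1] & \max\{kj_g+b_g,\ 3ka_g\}\\
\text{center group} & k\cdot\one[\phi_g\ge1] & \max\{kj_g+\one[j_g\ge2],\ ka_g\}
\end{array}
\]
Set
\[
M=\frac{2r}{k},\qquad m_A=\Bigl(\frac23+\frac2k\Bigr)r,\qquad m_F=\frac{k+17/6+4/k}{k+1}\,r ,
\]
and let $\cJ$ consist of the sets $S$ that obey all three of the following rules.
\begin{enumerate}
\item[(R1)] $D(S)\le M$.
\item[(R2)] $A(S)\le m_A$ or $A^*(S)\le|O|+2k$.
\item[(R3)] $F(S)\le m_F$ or $F^*(S)\le|O|+2k$.
\end{enumerate}

\begin{lemma}\label{lem:nonmono-system}
For every outcome of $O$, the system $\cJ$ satisfies the conditions of Lemma~\ref{lem:plant}.
\end{lemma}
\begin{proof}
All five loads are monotone in $S$, so $\cJ$ is closed under subsets. A set of size at most $M$ has $D\le M$, $A\le M\le m_A$ and $F\le2M\le m_F$. Also $|O|\le2kr=k^2M$. This proves the first condition.

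Fix $S\in\cJ$. Let $y_g$ be the number of elements of $O_g\setminus S$ that are not blocked by $S$, and let $s_g=k|S_g|+y_g$. The second condition is equivalent to $\sum_gs_g\ge|O|$. We say that $o$ is blocked \emph{by a rule} if $S+o$ violates that rule. This can only happen if adding $o$ changes a load appearing in the rule. Adding a planted element raises $A^*$ and $F^*$ by at most $2k$ each. Hence, if a planted element is blocked by (R2) then $A^*(S)>|O|$, and if one is blocked by (R3) then $F^*(S)>|O|$.

\medskip\noindent\emph{Case 1: $F^*(S)>|O|$.} It suffices to show that $s_g\ge\psi_g$ for every group $g$.

Suppose first that $g$ is a leaf group. Among the $b_g$ classes met by $S\setminus O$, let $b'$ be the number whose planted leaf is in $S$. Then $|S_g|\ge j_g+b'$. The planted leaves of the other $b_g-b'$ classes change no load, so they are not blocked. Thus $s_g\ge kj_g+b_g$.

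We must also show that $s_g\ge3k$ when $a_g=1$. If $j_g\ge2$, this holds because $|S_g|\ge3$. If $j_g\le1$, then after adding any planted leaf we still have $j_g\le2$, $\phi_g=2$ and $\psi_g=3k$. So no load changes, and no element of $O_g$ is blocked. The center is in $S$ but not in $O_g$, and therefore $s_g\ge k+|O_g|=3k$.

Suppose next that $g$ is a center group. The bound $s_g\ge k(j_g+a_g)$ gives $s_g\ge\psi_g$ unless $j_g\ge2$ and $a_g=0$. In that case adding the center changes no load, so $y_g=1$ and $s_g\ge kj_g+1=\psi_g$.

\medskip\noindent\emph{Case 2: $F^*(S)\le|O|$.} Now no planted element is blocked by (R3). We claim that $s_g\ge|O_g|$ whenever no element of $O_g$ is blocked by (R2). If no element of $O_g$ is blocked at all, this is immediate. Otherwise one of them is blocked by (R1), so $j_g\ge2$ and $s_g\ge2k\ge|O_g|$.

If no planted element is blocked by (R2), summing the claim over the groups completes the proof. Otherwise $A^*(S)>|O|$, and it suffices to show that $s_g\ge\alpha_g$ for every group with $\phi_g\ge1$. For a center group, $s_g\ge k|S_g|\ge k$. For a leaf group, adding an element of the group changes neither $A$ nor $A^*$, so the claim applies and gives $s_g\ge2k$.
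\end{proof}

Let $\cI$ be the resulting $k$-system, and note that $kM=2r$. The system $\cI$ always contains
\[
\cV=\{S:|S|\le2r,\ D(S)\le M,\ A(S)\le m_A,\ F(S)\le m_F\}.
\]

\begin{lemma}\label{lem:nonmono-hide}
For every fixed $S\notin\cV$, we have $\Pr[S\in\cI]\le2^{-\Omega(r)}$, where the implied constant depends only on $k$.
\end{lemma}
\begin{proof}
All sets of size at most $M$ are in $\cV$, so $|S|>M$. For $S\subseteq O$ to be possible, $S$ must meet at least $M/(2k)$ groups. Each of these groups independently satisfies $S_g\subseteq O_g$ with probability at most $\gamma$. Hence $\Pr[S\subseteq O]\le\gamma^{r/k^2}$.

It remains to bound $\Pr[S\in\cJ]$ when $|S|\le2r$ and $D(S)\le M$. Suppose first that $A(S)>m_A$. Then
\[
\bE[A^*(S)]=k(1+\gamma)A(S)>\Bigl(\frac{3k}2+1\Bigr)\Bigl(\frac23+\frac2k\Bigr)r>\Bigl(k+\frac52\Bigr)r .
\]
Otherwise $A(S)\le m_A$ and $F(S)>m_F$. We claim that every group satisfies
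\[
\bE[\psi_g]\ \ge\ (k+\gamma)\phi_g+(1-\gamma)\one[\phi_g\ge2]-j_g/k .
\]
If $\phi_g=j_g$, this follows from the first terms of the two maxima defining $\psi_g$, because the expectation of $b_g$ in a leaf group is at least $(1-1/k)j_g$. If $\phi_g\ne j_g$, then $a_g=1$ and $\phi_g=2$, and the second terms give
\[
\bE[\psi_g]\ge3k\gamma+k(1-\gamma)=2k+2\ge2(k+\gamma)+(1-\gamma).
\]
We sum the claim over the groups, and use \eqref{eq:doubles} and $1-\gamma\le1/2$ to get
\begin{align*}
\bE[F^*(S)]&\ \ge\ (k+1)F(S)-(1-\gamma)\bigl(A(S)+D(S)\bigr)-|S|/k\\
&\ >\ \Bigl(k+\frac{17}6+\frac4k\Bigr)r-\frac12\Bigl(\frac23+\frac4k\Bigr)r-\frac{2r}k\ =\ \Bigl(k+\frac52\Bigr)r .
\end{align*}

Let $Y=A^*(S)-|O|$ in the first case and $Y=F^*(S)-|O|$ in the second. In both cases $S\in\cJ$ requires $Y\le2k$, while $\bE[Y]\ge r/k$ by \eqref{eq:planted}. The variable $Y$ is a sum of $r$ independent terms, one for each group, each of absolute value $O(k^2)$. Lemma~\ref{lem:hoeffding} gives $\Pr[Y\le2k]\le2^{-\Omega(r)}$.
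\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonmono}]
Every $S\in\cV$ has $f(S)\le F(S)\le m_F$, and $f$ is at most $2kr$ everywhere. By Lemmata~\ref{lem:hide} and~\ref{lem:nonmono-hide}, an algorithm with $2^{o(n)}$ queries has ratio at least $\bE[f(O)]/(m_F+o(1))$. By \eqref{eq:planted}, this tends to
\begin{align*}
(k+1)\,\frac{k+3-2/k}{k+17/6+4/k}
&=k+1+\Bigl(\frac16-\frac6k\Bigr)\frac{k+1}{k+17/6+4/k}\\
&\ge k+1+\Bigl(\frac16-\frac6k\Bigr)\Bigl(1-\frac2k\Bigr)
\ >\ k+\frac76-\frac7k . \qedhere
\end{align*}
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Replacing disjointness by prices removes the $\sqrt k$ term from non-monotone submodular maximization over $k$-systems, and it does so deterministically. For every integer $k\ge2$, the optimal ratio is $k+1$ for monotone objectives and lies between $k+1$ and $k+2+1/k$ for general ones. For large $k$, the latter is at least $k+7/6-o(1)$.

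Two questions remain open. The first is the exact additive constant for non-monotone objectives. The second concerns $k$-extendible systems, which our hardness results do not cover. For monotone objectives over that class, the optimal ratio is still only known to lie between $(1-e^{-1/k})^{-1}$ and $k+1$.

\end{document}
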